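\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\rH}{\mathrm H}
\newcommand{\rL}{\mathrm L}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\SO}{\operatorname{SO}}
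\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lifting properties, relative property (T) and lattices]
{Lifting properties for full C$^*$-algebras of lattices\\ and of groups with relative property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for semidirect products with amenable kernel, all cohomological hypotheses can be removed from a theorem of Ioana, Spaas and Wiersma: if $\Lambda$ is an infinite amenable group and $(\Lambda\rtimes\Sigma,\Lambda)$ has relative property (T), then $C^*(\Lambda\rtimes\Sigma)$ fails the local lifting property (LLP). The same method shows that the LLP fails for every lattice in a simple algebraic group of rank at least two over a local field. We also prove that the lifting property (LP) is a measure equivalence invariant, and we determine which lattices in semisimple groups have it. They are exactly the lattices in rank one groups without property (T). In particular, all real and complex hyperbolic lattices have the LP.
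\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A unital C$^*$-algebra has the {\it lifting property} (LP) if every unital completely positive (u.c.p.) map from it into a quotient $B/J$ lifts to a u.c.p. map into $B$. It has Kirchberg's {\it local lifting property} (LLP) \cite{Ki93} if such lifts exist on all finite dimensional operator subsystems. The full C$^*$-algebra $C^*(\Gamma)$ of a countable group has the LP if $\Gamma$ is amenable \cite{CE76} or free \cite{Ki94}. Fournier-Facio and Willett \cite{FFW26} recently added many examples, among them the finitely generated fundamental groups of manifolds of dimension at most three.

The first negative results are due to Ozawa \cite{Oz04a} and Thom \cite{Th10}. A general criterion was then found by Ioana, Spaas and Wiersma. By \cite[Theorem A]{ISW20}, $C^*(\Gamma)$ fails the LLP if some pair $(\Gamma,\Lambda)$ has relative property (T) and $\Gamma$ carries scalar $2$-cocycles which (1) are non-trivial on $\Lambda$, (2) converge pointwise to $1$, and (3) come from finite dimensional projective representations. They verified these conditions for $\Z^2\rtimes\SL_2(\Z)$ and related semidirect products, using the invariant symplectic form. Very recently, Ioana \cite{Io26} and Roydor \cite{Ro26} proved that $C^*(\F_2\times\F_2)$ fails the LLP (see also \cite{Ma26}). Whether every higher rank arithmetic group fails the LP or the LLP is recorded as an open problem in the introduction of \cite{FFW26}.

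Our first result is an obstruction to the LLP which involves neither cocycles nor finite dimensional representations.

\begin{main}\label{A}
Let $\Gamma$ be a countable group, $\Lambda<\Gamma$ an amenable subgroup and $\Sigma<\Gamma$ a subgroup normalizing $\Lambda$. If $C^*(\Gamma)$ has the \emph{LLP}, then $\Lambda$ admits a mean which is invariant under left translation by $\Lambda$ and under conjugation by $\Sigma$.

In particular, if $\Gamma=\Lambda\rtimes\Sigma$ with $\Lambda$ infinite and amenable, and $(\Gamma,\Lambda)$ has relative property (T), then $C^*(\Gamma)$ fails the \emph{LLP}.
\end{main}

The criterion of \cite{ISW20} allows an arbitrary subgroup $\Lambda$, so Theorem \ref{A} does not formally contain it. It does contain all of the applications in \cite[Corollary B]{ISW20}, and it removes two restrictions made there. For rings, it was assumed that $R$ is commutative and $2R$ is infinite, which excludes polynomial rings in characteristic two. For acting groups, a non-abelian free subgroup was needed.

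\begin{mcor}\label{B}
The full C$^*$-algebras of the following groups fail the \emph{LLP}:
\begin{enumerate}
\item $R^2\rtimes\EL_2(R)$ and $\EL_n(R)$, $n\geq3$, for every infinite finitely generated unital ring $R$;
\item the wreath product $A\wr\Sigma$, for all countable groups $A\neq\{e\}$ and $\Sigma$ with $\Sigma$ non-amenable.
\end{enumerate}
\end{mcor}

For a lattice, it is enough to find the obstruction in the ambient group.

\begin{main}\label{C}
Let $\Gamma$ be a lattice in a locally compact second countable group $G$. Suppose that $G$ has a closed unimodular subgroup $H=N\rtimes F_0$ without the Haagerup property, where $N$ is amenable and $F_0$ is discrete and free. Then $C^*(\Gamma)$ fails the \emph{LLP}.

In particular, this holds if $G$ has a direct factor $\mathbf G(k)$, where $k$ is a local field and $\mathbf G$ is a connected almost $k$-simple group of $k$-rank at least two.
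\end{main}

No information on the subgroups of $\Gamma$ is required here. For instance, Theorem \ref{C} covers the cocompact lattices of $\SL_3(\R)$ and $\SL_3(\mathbb Q_p)$.

For the LP we obtain a complete classification. By a {\it semisimple group} we mean a product $G=\prod_{i=1}^m\mathbf G_i(k_i)$, where $m\geq 1$, each $k_i$ is a local field and each $\mathbf G_i$ is a connected almost $k_i$-simple group of positive $k_i$-rank. The {\it rank} of $G$ is the sum of these ranks.

\begin{main}\label{D}
Let $\Gamma$ be a lattice in a semisimple group $G$. Then $C^*(\Gamma)$ has the \emph{LP} if and only if $G$ has rank one and does not have property (T).

Moreover, $C^*(\Gamma)$ has the \emph{LP} for every discrete subgroup $\Gamma$ of $\SO(n,1)$ or $\SU(n,1)$, $n\geq2$.
\end{main}

Thus the LP fails for all higher rank lattices, which settles the problem from \cite{FFW26} for the LP. It also fails for all lattices in $\Sp(n,1)$, $n\geq 2$, and in $\mathrm F_{4(-20)}$. Some of the negative cases appear in \cite{ISW20}: lattices in $\SL_3(\R)$, lattices in Hermitian Lie groups with property (T), and arithmetic groups of rank at least two over a number field. Lattices containing $\F_2\times\F_2$ are covered by \cite{Io26,Ro26}. On the positive side, lattices in $\SO(2,1)$ and $\SO(3,1)$ are covered by \cite{FFW26}. To our knowledge, the LP and the LLP were both unknown for real hyperbolic lattices in dimension at least four, and for complex hyperbolic lattices in complex dimension at least two.

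The proof of Theorem \ref{D} uses two general results. The notion of measurable embedding in the first one is recalled in Section \ref{ssec:ME}.

\begin{main}\label{E}
Let $\Lambda$ and $\Gamma$ be countable groups such that $\Lambda$ measurably embeds into $\Gamma$. If $C^*(\Gamma)$ has the \emph{LP}, then so does $C^*(\Lambda)$. In particular, the \emph{LP} is invariant under measure equivalence.
\end{main}

The second answers, for ergodic actions, the question raised in \cite[Remark 1.6]{ISW20}.

\begin{main}\label{F}
Let $\Gamma$ be a countable group with property (T). For every ergodic probability measure preserving (p.m.p.) action $\Gamma\curvearrowright(X,\mu)$, the natural map
$$\rH^2(\Gamma,\rL^2(X,\R))\rightarrow\rH^2(\Gamma,\rL^0(X,\R))$$
is injective. If $\rH^2(\Gamma,V)\neq0$ for some unitary representation $V$, then $C^*(\Gamma)$ fails the \emph{LP}.
\end{main}

\begin{remark}
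Two problems are left open. First, we do not prove that every infinite property (T) group fails the LP or the LLP (see \cite[Question 1.9]{FFW26} and \cite{Pi23}). Second, we do not know whether Theorem \ref{D} holds with the LLP in place of the LP. The undecided cases are lattices in $\Sp(n,1)$ and $\mathrm F_{4(-20)}$, and irreducible lattices in products of two or more rank one groups. If one of them had the LLP, its full C$^*$-algebra would be a separable C$^*$-algebra with the LLP but not the LP.
\end{remark}

\subsection*{Outline of the proofs}
Theorems \ref{A} and \ref{C} come from Proposition \ref{kernels}. An equivalence relation which is an extension of a hyperfinite relation by a free group can be modelled asymptotically inside an action of a free group. If the relation maps injectively to a group with the LLP, then the models can be made positive definite. This allows us to transport the radial multipliers of the free group to the relation. Theorem \ref{C} follows by induction to $H$.

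For Theorem \ref{A} we obtain the relation from a tree-indexed random walk (cf. \cite{BP94}), which plays the role of the Gaboriau--Lyons theorem \cite{GL09}. We then take square roots of normal states, an idea of Ozawa and Popa \cite{OP10}. Ozawa \cite{Oz12} used this idea to derive the conclusion of Theorem \ref{A} from weak amenability.

The proof of Theorem \ref{E} is an operator valued version of the usual induction of positive definite functions along a coupling. Theorem \ref{F} combines a rescaling argument in the style of \cite{Sh00} with \cite[Corollary E]{ISW20}.

For the positive part of Theorem \ref{D}, we use the spherical complementary series of $\SU(n,1)$ as a homotopy, as in proofs of $K$-amenability (see \cite{FH93}). At its tempered end, lifts exist by nuclearity. We prove that second cohomology vanishes along the whole homotopy, by means of a gradient flow which contracts areas. The defect diminishing method of \cite{DGLT20} then carries the lifts towards the trivial representation.

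\subsection*{Organization of the paper}
Section 2 collects background. Theorem \ref{A} and Corollary \ref{B} are proved in Section 3, Theorem \ref{C} in Section 4, Theorems \ref{E} and \ref{F} in Section 5, and Theorem \ref{D} in Section 6.

\section{Preliminaries}

Throughout, $\omega$ is a free ultrafilter on $\mathbb N$. Measure spaces are standard and $\sigma$-finite, and invariant null sets are discarded without comment.

\subsection{Lifting results}
We write $u_g$ for the canonical unitaries of $C^*(\Gamma)$. We identify u.c.p. maps $C^*(\Gamma)\to B$ with positive definite functions $\psi:\Gamma\to B$ such that $\psi(e)=1$. The following facts will be used.

\begin{enumerate}
\item[(L1)] If $F$ is a countable free group, then $C^*(F)$ has the LP \cite{Ki94}. So, if $\Gamma$ is a quotient of $F$, then $C^*(\Gamma)$ has the LP exactly when the quotient map $C^*(F)\to C^*(\Gamma)$ has a u.c.p. right inverse.
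\item[(L2)] Separable nuclear C$^*$-algebras have the LP \cite{CE76}. If $A$ is separable, then the liftable u.c.p. maps $A\to B/J$ form a point-norm closed set \cite{Ar77}.
\item[(L3)] The LLP passes from $C^*(\Gamma)$ to $C^*(\Lambda)$ for $\Lambda<\Gamma$ \cite[Remark 1.2]{ISW20}.
\item[(L4)] Suppose that $C^*(\Gamma)$ has the LLP, and let $M$ be a separable tracial von Neumann algebra which embeds into $R^\omega$. Then every u.c.p. map $C^*(\Gamma)\to M^\omega$ has a u.c.p. lift to $\ell^\infty(\mathbb N,M)$. This is due to Kirchberg \cite{Ki93}; see \cite[Corollary 3.12]{Oz04b} and \cite[Section 2.2]{ISW20}.
\end{enumerate}

\subsection{Multipliers}\label{ssec:mult}
The {\it Schur norm} of a kernel on a set $I$ is the norm of entrywise multiplication by it on $\mathbb B(\ell^2I)$. For a function $m$ on a group $\Lambda$, let $\|m\|_{\rm cb}$ be the Schur norm of $(g,h)\mapsto m(gh^{-1})$. It equals the completely bounded norm of the multiplier $\lambda_g\mapsto m(g)\lambda_g$ of $\rL(\Lambda)$, which we also call $m$. If $\Lambda$ is amenable, then composing with the trivial character shows that $\lambda_g\mapsto m(g)$ is a functional on $C^*_r(\Lambda)=C^*(\Lambda)$ of norm at most $\|m\|_{\rm cb}$.

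Given a countable free group $F$, embed it into $\F_2$ and let $|\cdot|$ be the word length of $\F_2$. For $t>0$, the function $m_t(w)=e^{-t|w|}$ is positive definite. It is a $\|\cdot\|_{\rm cb}$-limit of finitely supported functions, because the norms of the indicator functions of spheres grow linearly. See \cite[Chapter 12]{BO08} for these facts.

\subsection{Measurable embeddings}\label{ssec:ME}
A countable group $\Lambda$ {\it measurably embeds} into $\Gamma$ if the two groups have commuting free measure preserving actions on a space $(\Omega,m)$, both with measurable fundamental domains, and the fundamental domain of $\Gamma$ has finite positive measure (see \cite{De22}). If both fundamental domains have finite measure, the groups are {\it measure equivalent}. Every discrete subgroup of a locally compact second countable group $G$ measurably embeds into every lattice of $G$, by taking $\Omega=G$. Passing to a finite index subgroup, or to the quotient by a finite normal subgroup, preserves the measure equivalence class \cite{Fu11}.

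\section{Proofs of Theorem \ref{A} and Corollary \ref{B}}

\subsection{Positive definite kernels from the LLP}
Consider the following data.
\begin{itemize}
\item A measure preserving hyperfinite equivalence relation $\cR_0$ on $(Y,\nu)$.
\item A measure preserving action on $Y$ of a countable free group $F_0$, such that $(w\times w)\cR_0=\cR_0$ and $(wy,y)\notin\cR_0$ for all $w\neq e$ and $y\in Y$. We let $\cR$ be the equivalence relation generated by $\cR_0$ and $F_0$.
\item A cocycle $\theta:\cR\to\Gamma$ into a countable group, so that $\theta(y'',y')\theta(y',y)=\theta(y'',y)$.
\item A set $Y_0\subset Y$ of finite positive measure such that $\theta(y',y)\neq e$ whenever $y,y'\in Y_0$ are distinct and equivalent. We put $\cS=\cR|_{Y_0}$.
\end{itemize}

\begin{proposition}\label{kernels}
If $C^*(\Gamma)$ has the \emph{LLP}, then there are Borel functions $\varphi_k:\cS\to[0,1]$, $k\in\mathbb N$, with the following properties.
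\begin{enumerate}
\item $\varphi_k$ is a positive definite kernel on each $\cS$-class, and $\varphi_k(y,y)=1$.
\item $\varphi_k\to1$ almost everywhere.
\item For all $k$ and $\eps>0$, there is a bounded Borel function $\varphi'$ on $\cS$ such that $\sup_y|\{y'\mid\varphi'(y',y)\neq0\}|<\infty$ and $\varphi_k-\varphi'$ has Schur norm at most $\eps$ on each class.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1: an asymptotic model in a free group.}
By \cite{FM77}, $\cR$ is the orbit relation of an action, not necessarily free, of a countable free group $F$. Choose a Borel map $j:\cR\to F$ with $j(y',y)y=y'$. Write $\cR_0$ as an increasing union of finite Borel relations, and let $p_n:Y\to Y$ be a Borel selector for the $n$-th one. Put $j_n(y)=j(p_ny,y)$.

As $F_0$ is free, there is a cocycle $c_n:F_0\times Y\to F$ with $c_n(s,y)=j(p_n(sy),p_ny)$ for every $s$ in a fixed basis of $F_0$. It satisfies $c_n(w,y)p_ny=p_n(wy)$. Moreover, $c_n(w,y)$ depends only on $w$ and on the points $p_n(w'y)$, where $w'$ runs through the terminal subwords of $w$. Since $F_0$ normalizes $\cR_0$, it follows that
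\begin{equation}\label{eventually}
(y_1,y_2)\in\cR_0\quad\Longrightarrow\quad c_n(w,y_1)=c_n(w,y_2)\ \text{ for all large }n.
\end{equation}
For $(y',y)\in\cR$, let $w$ be the unique element of $F_0$ with $(y',wy)\in\cR_0$. Set
$$\sigma_n(y',y)=j_n(y')^{-1}c_n(w,y)j_n(y)\quad\text{if }p_ny'=p_n(wy),$$
and $\sigma_n(y',y)=j(y',y)$ otherwise. Then $\sigma_n(y',y)y=y'$, and the first case occurs for all large $n$. By \eqref{eventually}, any three equivalent points satisfy
\begin{equation}\label{asymp}
\sigma_n(y'',y')\sigma_n(y',y)=\sigma_n(y'',y)\quad\text{for all large }n.
\end{equation}

{\it Step 2: lifting.}
Let $M=1_{Y_0}(\rL^\infty(Y)\rtimes F)1_{Y_0}$, with its normalized trace. If $W$ is a free p.m.p. $F$-space, then $M$ embeds into the von Neumann algebra of the restriction to $Y_0\times W$ of the orbit relation of $F\curvearrowright Y\times W$. This restriction is treeable \cite[Proposition 3.3]{JKL02}. Hence $M$ embeds into $R^\omega$ by \cite{EL10}.

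For a partial Borel bijection $\alpha$ with graph in $\cS$, define the partial isometry
$$v_n(\alpha)=\sum_{w\in F}u_w1_{\{y\in\operatorname{dom}\alpha\,\mid\,\sigma_n(\alpha y,y)=w\}}\in M.$$
By \eqref{asymp}, the map $\alpha\mapsto(v_n(\alpha))_n\in M^\omega$ preserves products, adjoints and traces. It therefore extends to an embedding $\rL(\cS)\to M^\omega$.

For $g\in\Gamma$, the set $\{(y',y)\in\cS\mid\theta(y',y)=g\}$ is the graph of a partial bijection $\alpha_g$, by the assumption on $Y_0$. The class of $y\in Y_0$ injects into $\Gamma$ via $y'\mapsto\theta(y',y)$. Under this injection, $\alpha_g$ acts on $\ell^2$ of the class as the compression of $\lambda_g$. So $g\mapsto\alpha_g\in\rL(\cS)$ is positive definite, and $\alpha_e=1$. By (L4), after passing to a subsequence, there are positive definite functions $\psi_n:\Gamma\to M$ with $\psi_n(e)=1$ and
\begin{equation}\label{close}
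\|\psi_n(g)-v_n(\alpha_g)\|_2\to0\quad\text{for all }g\in\Gamma.
\end{equation}

{\it Step 3: operator valued kernels.}
Fix $n$ and write $\psi_n(g)=\sum_wu_wa^g_w$, with $a^g_w\in\rL^\infty(Y_0)$. For $(y',y)\in\cS$, consider the formal sum
$$K_n(y',y)=\sum_{w\in F,\ wy=y'}a_w^{\theta(y',y)}(y)\,\lambda_w.$$
Then $K_n(y,y)=1$. We claim that $K_n$ is a positive definite $\rL(F)$-valued kernel on each class.

Represent $\rL^\infty(Y)\rtimes F$ on $\int^\oplus_Y\ell^2(F)\,d\nu$. On the fiber over $y$, the $(w_1,w_2)$ entry of $\psi_n(g)$ is $a^g_{w_1w_2^{-1}}(w_2y)$. Hence, for almost every $y\in Y$,
$$\big((g_1,w_1),(g_2,w_2)\big)\mapsto a^{g_1g_2^{-1}}_{w_1w_2^{-1}}(w_2y)$$
is a positive definite kernel on $\Gamma\times F$. Restricting it to the pairs $(\theta(wy,y),w)$, we see that
$$\kappa_y(w_1,w_2)=a^{\theta(w_1y,w_2y)}_{w_1w_2^{-1}}(w_2y)$$
is positive definite on $\{w\mid wy\in Y_0\}$. Now the $(w_1,w_2)$ entry of $K_n(y_1,y_2)$ vanishes unless $w_1^{-1}y_1=w_2^{-1}y_2$. If both points equal $y$, the entry is $\kappa_y(w_1,w_2)$. So the scalar matrix of $K_n$ over a class is a direct sum of matrices $\kappa_y$, and it is positive definite. By Cauchy--Schwarz, each $K_n(y',y)$ is a contraction on $\ell^2(F)$, and hence lies in $\rL(F)$. This proves the claim.

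{\it Step 4: scalar kernels.}
For $m:F\to\C$ with $\|m\|_{\rm cb}<\infty$, put
$$\varphi_n^m(y',y)=\tau\big(K_n(y',y)^*m(K_n(y',y))\big)=\sum_{wy=y'}m(w)\,|a_w^{\theta(y',y)}(y)|^2.$$
Let $I$ be a finite subset of a class. Schur multiplication by $\varphi_n^m$ on $\mathbb M_I(\C)$ is the composition of three maps:
$$[x_{y'y}]\mapsto[x_{y'y}K_n(y',y)],\qquad \mathrm{id}\otimes m,\qquad [z_{y'y}]\mapsto[\tau(K_n(y,y')z_{y'y})].$$
The first is unital and positive. So is the third, because the trace of a product of two positive elements of $\mathbb M_I(\rL(F))$ is non-negative. Both are therefore contractive. Hence $\varphi_n^m$ has Schur norm at most $\|m\|_{\rm cb}$ on each class, and it is positive definite if $m$ is.

If $m$ is finitely supported, then $\varphi_n^m(\cdot,y)$ is supported on at most $|\operatorname{supp}m|$ points. By Section \ref{ssec:mult}, each $\varphi_n^{m_t}$ thus satisfies (1) and (3). As $t\to0$, $\varphi_n^{m_t}(y',y)$ increases to $\|K_n(y',y)\|_2^2\leq1$. By \eqref{close}, the coefficient of $\lambda_{\sigma_n(y',y)}$ in $K_n(y',y)$ tends to $1$ in measure on the graph of each $\alpha_g$. A diagonal choice of $n$ and $t$ now gives (2).
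\end{proof}

\subsection{A spectral gap estimate}\label{ssec:gap}
Let $F_0$ be free on a set $S$ of $d\geq2$ elements. Let $E$ be the set of edges $\{v,sv\}$, $v\in F_0$, $s\in S$, of its Cayley tree, and write $e_s=\{e,s\}$. The group $F_0$ acts on this tree on the right. Given a symmetric probability measure $\mu$ on $\Gamma$, let $X=\Gamma^E$, with the measure $\mu^E$ and the action $(wx)_\epsilon=x_{\epsilon w}$. Let $c:F_0\times X\to\Gamma$ be the cocycle with $c(s,x)=x_{e_s}$ for $s\in S$. If $w$ has length $l$, then $c(w,\cdot)$ has law $\mu^{*l}$.

\begin{lemma}\label{gap}
Let $\pi:\Gamma\to\cU(\cH)$ be a unitary representation. Define unitaries $U_s$ on $\rL^2(X,\cH)$ by $(U_s\xi)(x)=\pi(c(s,x))^{-1}\xi(sx)$. Let $\xi$ be a unit vector with $\|U_s\xi-\xi\|\leq\eta$ for all $s\in S$, and put $\xi_\emptyset=\int_X\xi$. Then
$$\|\xi-\xi_\emptyset\|^2\leq\frac{1+2d\eta}{d-1}\qquad\text{and}\qquad\|\pi(\mu)\xi_\emptyset\|\geq1-2\|\xi-\xi_\emptyset\|-\eta.$$
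\end{lemma}

\begin{proof}
Let $\xi=\sum_A\xi_A$ be the Hoeffding (Efron--Stein) decomposition. Here $A$ runs through the finite subsets of $E$, and $\xi_A$ depends only on the coordinates in $A$ and has mean zero in each of them. Then $p(A)=\|\xi_A\|^2$ is a probability measure. For $s\in S\cup S^{-1}$, let $\mathcal B_s$ consist of the non-empty $A$ such that all vertices of $A$ farthest from $e$ lie in the branch at $e$ containing $s$. These $2d$ families are disjoint.

Fix $s\in S$. Removing $e_s$ splits the tree into a part containing $e$ and a part containing $s$. Let $a(A)$ be the largest distance from $e$ to a vertex of $A\setminus\{e_s\}$ in the first part. Let $b(A)$ be the largest distance from $s$ to such a vertex in the second part. An empty maximum is $0$. Put $\mathcal A_s=\{A\mid a(A)>b(A)\}$.

If $A\not\subset\{e_s\}$ and $A\notin\mathcal A_s$, then $A\in\mathcal B_s$. Also, if $As\in\mathcal A_s$, then $A\in\mathcal B_{s^{-1}}$. Membership in $\mathcal A_s$ depends only on $A\setminus\{e_s\}$. So the projection $Q$ onto the components indexed by $\mathcal A_s$ commutes with multiplication by $\pi(x_{e_s})^{-1}$. This gives
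$$p(\mathcal A_s)=\|Q\xi\|^2\leq\|QU_s\xi\|^2+2\eta=p(\{A\mid As\in\mathcal A_s\})+2\eta\leq p(\mathcal B_{s^{-1}})+2\eta.$$
Hence $p(\{A\mid A\not\subset\{e_s\}\})\leq p(\mathcal B_s)+p(\mathcal B_{s^{-1}})+2\eta$. When we sum over $s\in S$, each non-empty $A$ is counted at least $d-1$ times on the left. This proves the first inequality.

For the second, note that $\pi(\mu)\xi_\emptyset-\xi_\emptyset=\int_X(U_s\xi_\emptyset-\xi)$ has norm at most $\|\xi-\xi_\emptyset\|+\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
By (L3), we may assume that $\Lambda$ is normal and $\Sigma=\Gamma$. If $\Gamma/\Lambda$ is amenable, then so is $\Lambda\rtimes\Gamma$, and the mean exists. Assume from now on that $\Gamma/\Lambda$ is non-amenable. Let $\pi$ be the conjugation representation of $\Gamma$ on $\ell^2(\Lambda)$.

Fix a symmetric probability measure $\mu_0$ on $\Gamma$ with full support. By Kesten's theorem, $\rho=\|\lambda_{\Gamma/\Lambda}(\mu_0)\|<1$. We use the notation of Section \ref{ssec:gap} with $d=100$ and $\mu=\mu_0^{*j}$, and put
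$$X_0=\{x\in X\mid c(w,x)\notin\Lambda\text{ for all }w\neq e\}.$$
The complement of $X_0$ has measure at most $\sum_{l\geq1}(2d)^l\rho^{jl}$. Fix any $j$ for which this sum is less than $10^{-6}$.

Let $Z$ be a free p.m.p. $\Gamma$-space and $Y=X\times Z$. Let $\cR_0$ be the orbit relation of $\Lambda$ acting on the second coordinate. It is hyperfinite \cite{CFW81}. Let $F_0$ act by $w(x,z)=(wx,c(w,x)z)$. This action normalizes $\cR_0$, and $(wy,y)\notin\cR_0$ for $w\neq e$ because $F_0$ acts freely on $X$. Define $\theta((x',z'),(x,z))$ to be the element of $\Gamma$ sending $z$ to $z'$. Then $\theta(hwy,y)=hc(w,x)$ for $h\in\Lambda$ and $y=(x,z)$. So Proposition \ref{kernels} applies with $Y_0=X_0\times Z$. Let $\varphi_k$ be the resulting kernels.

For $x\in X_0$ and $h\in\Lambda$, put
$$f_{k,x}(h)=\int_Z\varphi_k((x,hz),(x,z))\,dz.$$
Then $f_{k,x}(h'h^{-1})=\int_Z\varphi_k((x,h'z),(x,hz))\,dz$. By (1), $f_{k,x}$ is positive definite. By (3), it is a $\|\cdot\|_{\rm cb}$-limit of functions in $\ell^1(\Lambda)$. As $\Lambda$ is amenable, Section \ref{ssec:mult} shows that $f_{k,x}$ defines a normal state on $\rL(\Lambda)$. Let $\xi_k(x)\in\ell^2(\Lambda)$ be the square root of its density. For $x\notin X_0$, let $\xi_k(x)$ be the normalized indicator function of the $k$-th set in a fixed F{\o}lner sequence of $\Lambda$. Then $\xi_k$ is a unit vector in $\rL^2(X,\ell^2(\Lambda))$. By (2), $\|\lambda_h\xi_k-\xi_k\|\to0$ for all $h\in\Lambda$.

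Let $s\in S$, suppose that $x,sx\in X_0$, and put $g=c(s,x)$. The kernel
$$\big((h',i'),(h,i)\big)\mapsto\int_Z\varphi_k\big(s^{i'}(x,h'z),s^i(x,hz)\big)\,dz$$
on $\Lambda\times\{0,1\}$ is positive definite and invariant under right translation by $\Lambda$. It yields a unitary representation of $\Lambda$ and two unit vectors. Their coefficients are $h\mapsto f_{k,x}(h)$ and $h\mapsto f_{k,sx}(ghg^{-1})$. Their inner product is $\int_Z\varphi_k(s(x,z),(x,z))\,dz$, which tends to $1$. So the norm distance between these two states tends to $0$. The Powers--St{\o}rmer inequality gives $\|\pi(g)^{-1}\xi_k(sx)-\xi_k(x)\|\to0$. Therefore
$$\limsup_k\|U_s\xi_k-\xi_k\|^2\leq8\cdot10^{-6}<(1/200)^2.$$
We apply Lemma \ref{gap} with $\eta=1/200$. For large $k$, the vector $\zeta_k=\int_X\xi_k$ satisfies $\|\xi_k-\zeta_k\|^2\leq2/99$, and hence $\|\pi(\mu_0)^j\zeta_k\|\geq1/2$. Also, $\|\zeta_k\|\leq1$ and $\|\lambda_h\zeta_k-\zeta_k\|\to0$ for all $h\in\Lambda$.

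Let $\cH_0$ be the space of $\lambda(\Lambda)$-invariant vectors in the ultrapower of $\ell^2(\Lambda)$. It is invariant under $\pi(\Gamma)$. We have shown that $\pi(\mu_0)^j$ has norm at least $1/2$ on $\cH_0$ for all large $j$. So $\pi(\mu_0)$ has norm $1$ on $\cH_0$. Since $\mu_0$ has full support, $\cH_0$ has almost $\pi(\Gamma)$-invariant vectors. A diagonal argument gives unit vectors $\zeta'_k\in\ell^2(\Lambda)$ which are almost invariant under both $\lambda(\Lambda)$ and $\pi(\Gamma)$. Any weak$^*$ cluster point of $(|\zeta'_k|^2)_k$ is a mean as required.

Finally, let $\Gamma=\Lambda\rtimes\Sigma$ with $\Lambda$ infinite. A mean as in the statement is a $\Gamma$-invariant mean on $\Gamma/\Sigma$. It gives almost invariant vectors in $\ell^2(\Gamma/\Sigma)$, which has no non-zero $\Lambda$-invariant vectors. This is incompatible with relative property (T). \qed

\subsection{Proof of Corollary \ref{B}}
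The pair $(R^2\rtimes\EL_2(R),R^2)$ has relative property (T) for every finitely generated unital ring $R$, by \cite{Sh99} in the commutative case and \cite{Ka07} in general. Since $R^2\rtimes\EL_2(R)<\EL_n(R)$ for $n\geq3$, (1) follows from Theorem \ref{A} and (L3).

For (2), let $C<A$ be a non-trivial cyclic subgroup and $\Lambda=\bigoplus_\Sigma C$. The non-amenable group $\Sigma$ acts on $\Lambda\setminus\{e\}$ with finite stabilizers. So the only $\Sigma$-invariant mean on $\Lambda$ is the point mass at $e$, and this is not translation invariant. \qed

\section{Proof of Theorem \ref{C}}

\subsection{The general case}
We assume that $C^*(\Gamma)$ has the LLP and show that $H$ has the Haagerup property.

Let $Z$ be a free p.m.p. $\Gamma$-space. On $\Omega=G\times Z$, consider the commuting actions $\gamma(g,z)=(\gamma g,\gamma z)$ of $\Gamma$ and $h(g,z)=(gh^{-1},z)$ of $H$. They preserve the product measure $m$. Let $X=D\times Z$, where $D\subset G$ is a fundamental domain for $\Gamma$, and normalize so that $m(X)=1$.

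Let $Y=\Omega/N=G/N\times Z$. Since $G$ and $H$ are unimodular, $\Gamma\times F_0$ acts on $Y$ preserving a $\sigma$-finite measure. This action is free. The action of $\Gamma$ is amenable \cite[Section 4.3]{Zi84}, so its orbit relation $\cR_0$ is hyperfinite \cite{CFW81}. Put $\theta(\gamma wy,y)=\gamma$ for $\gamma\in\Gamma$ and $w\in F_0$. Let $Y_1\subset Y$ be a Borel fundamental domain for $F_0$, and let $q:\Omega\to Y_1$ be the $H$-invariant projection.

Proposition \ref{kernels} applies to every $Y_0\subset Y_1$ of finite positive measure. We extend the resulting kernels by zero to $\cR|_{Y_1}$, let $Y_0$ increase to $Y_1$, and pull back by $q$. A diagonal choice gives $H$-invariant functions $K_k(\gamma x,x)\in[0,1]$, for $x\in\Omega$ and $\gamma\in\Gamma$, such that:
\begin{enumerate}
\item[(a)] $K_k$ is a positive definite kernel on each $\Gamma$-orbit;
\item[(b)] $K_k\to1$ almost everywhere;
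\item[(c)] $K_k(\gamma x,x)\to0$ as $\gamma\to\infty$, for all $k$ and almost all $x$.
\end{enumerate}
Here (c) follows from property (3), as the Schur norm dominates the supremum norm.

For $h\in H$, let $p_h(x)$ be the point of $\Gamma x$ which lies in $hX$. Then $p_{lh}(lx)=lp_h(x)$ for $l\in H$, and $H$ preserves the natural probability measure on $\Omega/\Gamma$. So
$$(h,h')\mapsto\int_{\Omega/\Gamma}K_k(p_h(x),p_{h'}(x))\,dx$$
is a left invariant positive definite kernel on $H$. The associated positive definite function is
$$f_k(h)=\sum_{\gamma\in\Gamma}\int_{X\cap\gamma^{-1}hX}K_k(\gamma x,x)\,dm(x).$$
It is continuous, since $|f_k(h)-f_k(h')|\leq m(hX\triangle h'X)$. By (b), $f_k\to1$ pointwise. By Raikov's theorem, $f_k/f_k(e)\to1$ uniformly on compact sets. For a finite set $I\subset\Gamma$,
$$0\leq f_k(h)\leq m(hX\cap IX)+\int_X\sup_{\gamma\notin I}K_k(\gamma x,x)\,dm(x).$$
The last term is small for large $I$, by (c). The first is a coefficient of the regular representation of $G$, so it vanishes at infinity on the closed subgroup $H$. Thus $f_k\in C_0(H)$, and $H$ has the Haagerup property.

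\subsection{Higher rank groups}
Let $\mathbf G$ be almost $k$-simple of $k$-rank at least two. There is a proper continuous homomorphism with finite central kernel from $\SL_3(k)$ or $\Sp_4(k)$ to $\mathbf G(k)$; see \cite[I.1.6.2 and I.2.3.4]{Ma91}. If $k=\C$, we restrict it to real points and replace $k$ by $\R$ below. The source contains a closed subgroup $V\rtimes\SL_2(k)$, where $V$ is $k^2$ or the space of symmetric $2\times2$ matrices. The pair $(V\rtimes\SL_2(k),V)$ has relative property (T) \cite[Sections 1.4 and 1.5]{BdHV08}.

Let $F_0<\SL_2(k)$ be a lattice which is a free group (see \cite{Lu91} for non-archimedean $k$). Then $H=V\rtimes F_0$ is unimodular. It meets the center of the source trivially, so it embeds as a closed subgroup of $\mathbf G(k)$. It has finite covolume in $V\rtimes\SL_2(k)$, which does not have the Haagerup property. By \cite[Proposition 6.1.5]{CCJJV01}, neither does $H$. \qed

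\section{Proofs of Theorems \ref{E} and \ref{F}}

\subsection{Proof of Theorem \ref{E}}
Let $\Omega$ be as in Section \ref{ssec:ME}, and let $X$ be a fundamental domain for $\Gamma$, of measure $1$. Put $Y=\Omega/\Lambda$, and write $[x]\in Y$ for the image of $x\in\Omega$. A fundamental domain for $\Lambda$ gives a Borel map $r:\Omega\to\Lambda$ with $r(hx)=hr(x)$. Then $\beta(g,[x])=r(gx)^{-1}r(x)$ is a cocycle $\Gamma\times Y\to\Lambda$.

Write $\Lambda$ as a quotient of a countable free group $F$. Let $B=C^*(F)$, let $q:B\to C^*(\Lambda)$ be the quotient map, and choose unitaries $v(h)\in B$ with $q(v(h))=u_h$. For a separable C$^*$-algebra $A$, let $\rL^\infty(Y;A)$ be the C$^*$-algebra of bounded Borel maps $Y\to A$, modulo equality almost everywhere. The map $q$ induces a $*$-homomorphism of reduced crossed products
$$\rL^\infty(Y;B)\rtimes_r\Gamma\longrightarrow\rL^\infty(Y;C^*(\Lambda))\rtimes_r\Gamma.$$
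Its image contains the unitaries $\lambda_gu_{\beta(g,\cdot)}$, and these form a representation of $\Gamma$. By the LP, this representation lifts to a positive definite function $\psi$ with $\psi(e)=1$.

Let $E$ be the conditional expectation onto $\rL^\infty(Y;B)$, and put
$$K(gx,x)=E(\lambda_g^*\psi(g))([x])\in B.$$
Then $K$ is $\Lambda$-invariant, $K(x,x)=1$ and $q(K(x',x))=u_{r(x')^{-1}r(x)}$. Applying $E$ to the positive matrix $[\lambda_{g_i}\psi(g_i^{-1}g_j)\lambda_{g_j}^*]_{i,j}$ and evaluating at $[x]$ gives $[K(g_i^{-1}x,g_j^{-1}x)]_{i,j}$. So $K$ is positive definite on almost every $\Gamma$-orbit.

For $h\in\Lambda$, let $p_h(x)$ be the point of $\Gamma x$ in $hX$, and let $a_h(x)=v\big(r(p_h(x))^{-1}h\big)$. Define
$$L_x(h,h')=a_h(x)^*\,K(p_h(x),p_{h'}(x))\,a_{h'}(x).$$
This is a positive definite $B$-valued kernel on $\Lambda$ which depends only on $\Gamma x$. It satisfies
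$$L_x(h,h)=1,\qquad q(L_x(h,h'))=u_{h^{-1}h'},\qquad L_{lx}(lh,lh')=L_x(h,h')\quad(l\in\Lambda).$$
The group $\Lambda$ preserves the probability measure on $\Omega/\Gamma$. So the Bochner integral $\int_{\Omega/\Gamma}L_x(h,h')\,dx$ depends only on $h^{-1}h'$. It defines a u.c.p. right inverse of $q$, and (L1) finishes the proof. \qed

\subsection{Proof of Theorem \ref{F}}
Let $\sigma$ denote the action of $\Gamma$ on functions on $X$, and let $S$ be a finite symmetric generating set. Let $c$ be a $2$-cocycle with values in $\rL^2(X,\R)$ such that $c=\partial b$ for some $b:\Gamma\to\rL^0(X,\R)$. For $t>0$, consider the maps $\beta:\Gamma\to\rL^0(X,\T)$ satisfying
\begin{equation}\label{primitive}
\beta(g)\sigma_g(\beta(h))=e^{itc(g,h)}\beta(gh)\quad\text{for all }g,h\in\Gamma.
\end{equation}
Put $|\beta|=\max_{s\in S}\|\beta(s)-1\|_2$, and let $\delta(t)$ be the infimum of $|\beta|$ over these maps. Taking $\beta=e^{itb}$ shows that $\delta(t)\to0$ as $t\to0$. Induction on word length in \eqref{primitive} gives constants $C_g$ with
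\begin{equation}\label{wordbound}
\|\beta(g)-1\|_2\leq C_g(|\beta|+t).
\end{equation}

We claim that $\delta(t)=O(t)$ as $t\to0$. Otherwise, there are $t_k\to0$ such that $\delta_k=\delta(t_k)$ satisfies $t_k/\delta_k\to0$. Choose solutions $\beta_k$ of \eqref{primitive} for $t=t_k$ with $|\beta_k|\leq2\delta_k$. Define affine isometries of $\rL^2(X,\C)$ by
$$A_k(g)v=\delta_k^{-1}\big(\beta_k(g)\sigma_g(1+\delta_kv)-1\big).$$
By \eqref{wordbound}, they induce affine isometries $A(g)$ of the Hilbert space ultrapower of $\rL^2(X,\C)$. The set $\mathcal K_k=\{v\mid\|1+\delta_kv\|_\infty\leq1\}$ contains $0$ and is preserved by each $A_k(g)$. For $v\in\mathcal K_k$,
$$\|A_k(g)A_k(h)v-A_k(gh)v\|_2\leq\delta_k^{-1}t_k\|c(g,h)\|_2\to0.$$
So $A$ is an isometric action of $\Gamma$ on the closed real affine span of the ultraproduct of the sets $\mathcal K_k$. By property (T), it has a fixed point $(v_k)_k$ \cite[Theorem 2.12.4]{BdHV08}. The functions $f_k=1+\delta_kv_k$ then satisfy
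$$\|f_k-1\|_2\to0\quad\text{and}\quad\|\beta_k(s)\sigma_s(f_k)-f_k\|_2=o(\delta_k)\quad(s\in S).$$
In particular, $\|\sigma_s(|f_k|)-|f_k|\|_2=o(\delta_k)$. The action is ergodic, so it has spectral gap. Thus $|f_k|$ is within $o(\delta_k)$ of a constant $m_k$, and $m_k\to1$. Write $f_k=|f_k|w_k$ with $w_k\in\rL^0(X,\T)$. Then $\|f_k-m_kw_k\|_2=o(\delta_k)$. Hence $\beta'_k(g)=\beta_k(g)\sigma_g(w_k)\overline{w_k}$ is a solution of \eqref{primitive} with $|\beta_k'|=o(\delta_k)$. This contradicts the definition of $\delta_k$ and proves the claim.

By the claim and \eqref{wordbound}, there are solutions $\beta_t$ for which $b_t(g)=(\beta_t(g)-1)/(it)$ stays bounded in $\rL^2$ as $t\to0$, for each $g$. Expanding \eqref{primitive} and using Cauchy--Schwarz gives
$$\|b_t(g)+\sigma_g(b_t(h))-b_t(gh)-c(g,h)\|_1=O(t).$$
Along a suitable sequence $t\to0$, the real part of $b_t(g)$ converges weakly to some $b'(g)\in\rL^2(X,\R)$ for every $g$. Then $c=\partial b'$. This proves injectivity.

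Now assume that $C^*(\Gamma)$ has the LP. By \cite[Corollary E]{ISW20}, $\rH^2(\Gamma,\rL^0(X,\R))=0$ for every ergodic p.m.p. action. So $\rH^2(\Gamma,V)=0$ whenever $V$ is a direct summand of the Koopman representation of such an action. This covers separable weakly mixing representations, via Gaussian actions. It also covers finite dimensional irreducible representations, via translation on the closure of the image of $\Gamma$.

Let $c$ be a $2$-cocycle with values in an arbitrary unitary representation $V$, which we may take to be separable. Then $V$ is a countable direct sum of representations of the two kinds above. So $c$ is a pointwise limit of coboundaries $\partial b_k$. The $1$-coboundaries form a closed subspace of $V^S$ by property (T), and we may assume that $b_k|_S$ is orthogonal to it. If the norms $\|b_k|_S\|$ were unbounded, then normalizing a subsequence would give a non-zero $1$-cocycle into the ultrapower of $V$ orthogonal to all $1$-coboundaries. Property (T) forbids this. Hence $b_k(g)$ is bounded for each $g$, and a weak cluster point of $(b_k)_k$ is a primitive of $c$. \qed

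\section{Proof of Theorem \ref{D}}

The main task of this section is to prove the following result.

\begin{theorem}\label{SU}
Let $\Gamma$ be a torsion-free cocompact lattice in $G=\SU(n,1)$, $n\geq2$. Then $C^*(\Gamma)$ has the \emph{LP}.
\end{theorem}

Let $X$ be the open unit ball of $\C^n$, and let $\bS$ be the unit sphere with its invariant probability measure. We give $X$ the $G$-invariant metric with curvature in $[-4,-1]$, for which
\begin{equation}\label{cosh}
\cosh d(x,y)=|1-\langle x,y\rangle|\,(1-|x|^2)^{-1/2}(1-|y|^2)^{-1/2}.
\end{equation}
For $\xi\in\bS$, let $P(x,\xi)=(1-|x|^2)|1-\langle x,\xi\rangle|^{-2}$. The Jacobian of $g^{-1}$ on $\bS$ is $P(g0,\cdot)^n$. The Busemann functions $b_\xi=-\frac12\log P(\cdot,\xi)$ have unit gradient and satisfy
\begin{equation}\label{busemann}
|1-\langle x,\xi\rangle|=(1+|x|)e^{b_\xi(x)-d(0,x)},\qquad\operatorname{Hess}b_\xi(v,v)\geq|v|^2-db_\xi(v)^2.
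\end{equation}
The function $\delta(x,y)=|1-\langle x,y\rangle|^{1/2}$ satisfies the triangle inequality on the closed ball. A $\delta$-ball of radius $r\leq\sqrt2$ in $\bS$ has measure comparable to $r^{2n}$ \cite[Section 5.1]{Ru80}.

\subsection{The complementary series}
Write $\rL^2(\bS)=\bigoplus_{p,q\geq0}\cH^{p,q}$, where $\cH^{p,q}$ consists of the harmonic polynomials of bidegree $(p,q)$. For $-n<t<n$, put $a=(n+t)/2$ and $b=(n-t)/2$. Let $A_t$ act on $\cH^{p,q}$ as the scalar
$$\lambda_{p,q}(t)=\prod_{l=0}^{p-1}\frac{l+a}{l+b}\ \prod_{l=0}^{q-1}\frac{l+a}{l+b}.$$
For $f,f'\in C^\infty(\bS)$, define
$$\langle f,f'\rangle_t=\langle A_tf,f'\rangle_{\rL^2},\qquad(\pi_t(g)f)(\xi)=P(g0,\xi)^{(n-t)/2}f(g^{-1}\xi).$$
For $t<0$, the eigenvalue formula \cite[Corollary 5.3]{FL12} says that
\begin{equation}\label{KS}
\langle f,f'\rangle_t=\kappa(t)\iint f(\xi)\overline{f'(\eta)}\,|1-\langle\xi,\eta\rangle|^{-(n+t)}\,d\xi\,d\eta.
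\end{equation}
Here $\kappa(t)=\mathsf G(b)^2/(\mathsf G(n)\mathsf G(-t))$, where $\mathsf G$ is Euler's gamma function. Note that $\kappa$ is analytic on $(-n,n)$. A change of variables in \eqref{KS} shows that $\pi_t$ preserves $\langle\cdot,\cdot\rangle_t$ for $t<0$. By analytic continuation, this holds for all $t\in(-n,n)$. For the same reason, \eqref{KS} holds for all such $t$ when $f$ and $f'$ have disjoint supports.

Fix $t_0\in(0,n)$. For $t\in[0,t_0]$ and $f\in C^\infty(\bS)$, put
$$\sigma_t(g)=A_t^{1/2}\pi_t(g)A_t^{-1/2},\qquad M_t(f)=A_t^{1/2}fA_t^{-1/2}.$$
Then $\sigma_t$ is a unitary representation of $G$ on $\rL^2(\bS)$. The map $M_t$ is a unital algebra homomorphism, which preserves adjoints only for $t=0$. We have $\sigma_t(g)M_t(f)\sigma_t(g)^*=M_t(f\circ g^{-1})$.

A {\it cutoff} is a smooth function $\chi:[0,2]\to[0,1]$ vanishing near $0$. Given a cutoff and $g\in\Gamma$, define $\chi_g\in C^\infty(\bS)$ by $\chi_g(g\xi)=\chi(|1-\langle g^{-1}0,\xi\rangle|)$. For an integer $r\geq0$, let $\Gamma_r=\{g\in\Gamma\mid r\leq d(0,g0)<r+1\}$.

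\begin{lemma}\label{series}
The maps $t\mapsto\sigma_t(g)$ and $t\mapsto M_t(f)$ are norm continuous on $[0,t_0]$. There are constants $C,N$, and a constant $C_\chi$ for each cutoff $\chi$, such that $M=M_t$ satisfies
\begin{equation}\label{bounds}
\|M(f)\|\leq C\|f\|_{C^N},\qquad\Big\|\sum_{g\in\Gamma_r}M(\chi_g)M(\chi_g)^*\Big\|\leq C_\chi(1+r),
\end{equation}
for all $t\in[0,t_0]$, $f\in C^\infty(\bS)$ and $r\geq0$.
\end{lemma}

\begin{proof}
Let $f\in\cH^{p',q'}$ and $m=p'+q'$. Multiplication by $f$ is a sum, over $|i|,|j|\leq m$, of operators of norm at most $\|f\|_\infty$ sending each $\cH^{p,q}$ into $\cH^{p+i,q+j}$. Conjugation by $A_t^{1/2}$ multiplies such an operator by $(\lambda_{p+i,q+j}/\lambda_{p,q})^{1/2}$ on $\cH^{p,q}$. The ratio is a product of at most $2m$ factors $(1+t/(l+b))^{\pm1}$, in which each $l$ occurs at most twice. So it is bounded by a fixed power of $2+m$, and it is equicontinuous in $t$ as $p$ and $q$ vary. The components of a smooth function decay rapidly. The continuity of $t\mapsto M_t(f)$ and the first bound follow.

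Next, let $e\in\C^n$ be a unit vector, and let $g_s$ be the one-parameter group of transvections with $g_s0=\tanh(s)e$. The generator of $\pi_t(g_s)$ sends $f\in\cH^{p,q}$ to
$$-\sum_i\big(e_i\,\partial_{z_i}f+\overline{e_i}\,\partial_{\bar z_i}f\big)+(p+b)\langle z,e\rangle f+(q+b)\overline{\langle z,e\rangle}f.$$
This lies in the sum of the four spaces $\cH^{p\pm1,q}$ and $\cH^{p,q\pm1}$. Let $L$ be the contraction which sends $f\in\cH^{p,q}$ to the $\cH^{p+1,q}$-component of $\langle z,e\rangle f$. The part of the generator of $\sigma_t(g_s)$ which raises $p$ is then
$$\sqrt{(p+a)(p+b)}\,L=\sqrt{(p+n/2)^2-t^2/4}\;L\quad\text{on }\cH^{p,q}.$$
The part which raises $q$ has the same form, and the two lowering parts are determined by skew-symmetry. So the generators for $t$ and $t'$ differ by a bounded operator of norm $O(|t-t'|)$. By Duhamel's formula, $t\mapsto\sigma_t(g_s)$ is norm continuous. The stabilizer of $0$ acts independently of $t$, and together with the transvections it generates $G$. This proves the continuity of $t\mapsto\sigma_t(g)$.

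We turn to the second bound. Implicit constants below depend only on $\Gamma$, $t_0$ and $\chi$. The functions $\chi_g\circ g$ are bounded in $C^N$, so $\|M_t(\chi_g)\|=\|M_t(\chi_g\circ g)\|\lesssim1$. Let $g\in\Gamma_r$. Since $P(g0,\xi)P(g^{-1}0,g^{-1}\xi)=1$, every $\xi\in\operatorname{supp}\chi_g$ satisfies $P(g0,\xi)\asymp e^{2r}$ and $\delta(g0,\xi)\asymp e^{-r}$. For $f\in C^\infty(\bS)$, put $f_1=\pi_t(g^{-1})f$. As $\lambda_{p,q}(t)\geq1$, we have $\|f_1\|_{\rL^1}\leq\|f_1\|_t=\|f\|_t$. Hence
\begin{equation}\label{L1}
\int|\chi_gf|=\int\chi_g(\xi)P(g0,\xi)^{-\frac{n+t}2}|f_1(g^{-1}\xi)|P(g0,\xi)^n\,d\xi\lesssim e^{-(n+t)r}\|f\|_t.
\end{equation}
Let $g,h\in\Gamma_r$ and $\ell=d(g0,h0)$. By \eqref{cosh}, $\delta(g0,h0)^2\asymp e^{\ell-2r}$. If $\ell$ exceeds a suitable constant, then the supports of $\chi_g$ and $\chi_h$ are at $\delta$-distance at least $\delta(g0,h0)/2$. In this case, \eqref{KS} and \eqref{L1} give $|\langle\chi_hf,\chi_gf'\rangle_t|\lesssim e^{-(n+t)\ell}\|f\|_t\|f'\|_t$. We conclude that
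$$\|M_t(\chi_g)^*M_t(\chi_h)\|\lesssim e^{-nd(g0,h0)}\quad\text{for all }g,h\in\Gamma_r.$$

The caps $\{\xi\mid\delta(h0,\xi)\leq2e^{-r}\}$, for $h\in\Gamma_r$, have measure $\gtrsim e^{-2nr}$. They have bounded overlap, by \eqref{cosh} and the discreteness of $\Gamma$. Those with $d(g0,h0)\leq j$ lie in a $\delta$-ball of radius $\lesssim e^{j/2-r}$. So the number of such $h$ is $\lesssim e^{nj}$. Since $d(g0,h0)\leq2r+2$, we get $\sum_{h\in\Gamma_r}e^{-nd(g0,h0)}\lesssim1+r$. By Schur's test, the matrix $[M_t(\chi_g)^*M_t(\chi_h)]_{g,h\in\Gamma_r}$ has norm $\lesssim1+r$. Its norm equals that of $\sum_{g\in\Gamma_r}M_t(\chi_g)M_t(\chi_g)^*$.
\end{proof}

\subsection{A flow which contracts areas}
For $\zeta=(\xi,\eta)\in\bS\times\bS$, let $\Phi^\zeta_s$ be the flow of the vector field $Z^\zeta=-\nabla(b_\xi+b_\eta)$ on $X$. It is smooth in all variables, also where $\xi=\eta$. It has speed at most $2$, and $g\Phi_s^\zeta=\Phi_s^{g\zeta}g$ for $g\in G$.

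\begin{lemma}\label{flow}
Let $W$ be a compactly supported smooth $2$-form on $X$. For $x\in X$ and an integer $T\geq1$, define $k_{x,T}:\bS\times\bS\to\Lambda^2T_x^*X$ by $k_{x,T}(\zeta)=((\Phi_T^\zeta)^*W)_x$. There are constants $C$ and $C_N$, $N\in\mathbb N$, independent of $x$ and $T$, such that:
\begin{enumerate}
\item if $k_{x,T}(\xi,\eta)\neq0$, then $d(0,x)\leq2T+C$ and $\min(b_\xi(x),b_\eta(x))\geq d(0,x)-C$;
\item $\|k_{x,T}\|_{C^N}\leq C_NT^{C_N}e^{-T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{busemann}, the Hessian of $b_\xi+b_\eta$ is non-negative, and its trace on every $2$-plane is at least $2$. So for $s\geq0$, the map $\Phi_s^\zeta$ does not increase lengths, and it multiplies areas by at most $e^{-2s}$. In particular,
\begin{equation}\label{sup}
\|k_{x,T}\|_\infty\leq\|W\|_\infty e^{-2T}.
\end{equation}
Along a non-constant trajectory, write $|Z^\zeta|=2z$, so that $0<z\leq1$. Both $b_\xi$ and $b_\eta$ have derivative $-2z^2$ along it. By \eqref{busemann},
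$$8zz'=-2\operatorname{Hess}(b_\xi+b_\eta)(Z^\zeta,Z^\zeta)\leq-16z^2(1-z^2).$$
Thus $2z-2z^2\leq-z'$. Integrating, for all $y\in X$ and $s\geq0$ we get
\begin{equation}\label{straight}
d(y,\Phi_s^\zeta y)\leq b_\xi(y)-b_\xi(\Phi_s^\zeta y)+1,
\end{equation}
and likewise for $\eta$.

Put $x_j=\Phi_j^\zeta x$ for $0\leq j\leq T$. If $x_T\notin\operatorname{supp}W$, then $k_{x,T}$ vanishes near $\zeta$. Suppose that $x_T\in\operatorname{supp}W$. Then \eqref{straight} gives $\min(b_\xi(x_j),b_\eta(x_j))\geq d(0,x_j)-C$ for all $j$. With the speed bound, this proves (1). By \eqref{busemann}, it also shows that $|1-\langle x_j,\xi\rangle|$ and $|1-\langle x_j,\eta\rangle|$ are at least $e^{-C}$.

Choose $g_j\in G$ with $g_j0=x_j$. The map $g_j^{-1}$ is linear fractional, with uniformly bounded coefficients and denominator $1-\langle\cdot,x_j\rangle$ \cite[Section 2.2]{Ru80}. So its derivatives of each order at $\xi$ and $\eta$ are uniformly bounded. Consider the maps
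$$f_j(v,\zeta')=g_{j+1}^{-1}\Phi_1^{\zeta'}(g_jv)=g_{j+1}^{-1}g_j\,\Phi_1^{g_j^{-1}\zeta'}(v).$$
The elements $g_{j+1}^{-1}g_j$ lie in a fixed compact set. Hence the derivatives of each order of $f_j$ at $(0,\zeta)$ are uniformly bounded. Moreover, $f_j(0,\zeta)=0$ and $\|\partial_vf_j(0,\zeta)\|\leq1$.

Let $u_j(v,\zeta')=g_j^{-1}\Phi_j^{\zeta'}(g_0v)$, so that $u_{j+1}=f_j(u_j,\zeta')$. Let $D_l(j)$ be the norm of the $l$-th derivative of $u_j$ at $(0,\zeta)$. The chain rule gives
$$D_l(j+1)\leq D_l(j)+C'_l\Big(1+\sum_{i<l}D_i(j)\Big)^l.$$
By induction on $l$, $D_l(T)$ is bounded by a polynomial in $T$. Since $g_T$ lies in a fixed compact set, $\|k_{x,T}\|_{C^{2N}}$ is also bounded by a polynomial in $T$. Now (2) follows from \eqref{sup} and the interpolation inequality $\|k\|_{C^N}^2\lesssim\|k\|_\infty\|k\|_{C^{2N}}$.
\end{proof}

\subsection{Vanishing of second cohomology and stability}

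\begin{proposition}\label{vanishing}
Let $D$ be a unital C$^*$-algebra and $\rho:\Gamma\to\cU(D)$ a homomorphism. Suppose that there is a unital algebra homomorphism $M:C^\infty(\bS)\to D$ satisfying \eqref{bounds} and $\rho(g)M(f)\rho(g)^*=M(f\circ g^{-1})$. Then $\rH^2(\Gamma,D)=0$, where $\Gamma$ acts by $g\cdot y=\rho(g)y\rho(g)^*$.
\end{proposition}

\begin{proof}
Put $(f\otimes\overline{f'})\bullet y=M(f)yM(f')^*$ for $y\in D$. By expansion in spherical harmonics and the first bound in \eqref{bounds}, this extends to a $C^\infty(\bS\times\bS)$-module structure on $D$. For suitable $C'$ and $N'$, we have $\|k\bullet y\|\leq C'\|k\|_{C^{N'}}\|y\|$. Since $g\cdot(k\bullet y)=(k\circ g^{-1})\bullet(g\cdot y)$, it follows that
\begin{equation}\label{module}
\|k\bullet y\|\leq C'\|k\circ g\|_{C^{N'}}\|y\|\quad\text{for all }g\in\Gamma.
\end{equation}

Lift a smooth triangulation of the closed manifold $\Gamma\backslash X$ to $X$, and orient the simplices invariantly. Then $\rH^*(\Gamma,D)$ is the cohomology of the complex $(\mathcal C^*,d)$ of $\Gamma$-equivariant $D$-valued simplicial cochains. Each $\mathcal C^j$ is a Banach space for the supremum norm. Let $W_\Delta$ be the smooth Whitney form of a simplex $\Delta$ \cite[Chapter IV]{Wh57}, built from an invariant partition of unity. These forms have compact support and depend equivariantly on $\Delta$. On scalar cochains, $c\mapsto\sum_\Delta c(\Delta)W_\Delta$ is a chain map, and it is a right inverse of integration over simplices.

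For an integer $T\geq1$, define smooth functions of $\zeta\in\bS\times\bS$ by
$$\tau(\Delta,\Delta')=\int_\Delta(\Phi_T^\zeta)^*W_{\Delta'},\qquad h(\Delta,\Delta')=-\int_\Delta\int_0^T(\Phi_s^\zeta)^*\iota_{Z^\zeta}W_{\Delta'}\,ds.$$
These matrices have finite propagation, and they are invariant under the simultaneous action of $\Gamma$ on $\Delta$, $\Delta'$ and $\zeta$. Cartan's formula gives $1-\tau=dh+hd$ for each $\zeta$. We let $\tau$ act on $\mathcal C^*$ by $(\tau c)(\Delta)=\sum_{\Delta'}\tau(\Delta,\Delta')\bullet c(\Delta')$, and similarly for $h$. Then $1-\tau=dh+hd$ on $\mathcal C^*$.

It suffices to show that $\tau$ has norm less than $1$ on $\mathcal C^2$ for large $T$. Indeed, $1-\tau$ is then invertible on the closed subspace of $2$-cocycles, where it equals $dh$.

Let $\Delta,\Delta'$ belong to a fixed finite set of representatives for the orbits of $2$-simplices. Put $k_g=\tau(\Delta,g\Delta')$, so that $k_g\circ g=\tau(g^{-1}\Delta,\Delta')$. The simplex $g^{-1}\Delta$ lies within bounded distance of $g^{-1}0$. We apply Lemma \ref{flow} to $W_{\Delta'}$. It shows that $\|k_g\circ g\|_{C^{N'}}\leq CT^Ce^{-T}$, and that $k_g=0$ unless $d(0,g0)\leq2T+C$. With \eqref{busemann}, it also provides a cutoff $\chi$, independent of $g$ and $T$, such that $k_g=(\chi_g\otimes\chi_g)k_g$. For $c\in\mathcal C^2$, we can therefore write
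$$\sum_{g\in\Gamma_r}k_g\bullet c(g\Delta')=\sum_{g\in\Gamma_r}M(\chi_g)\big(k_g\bullet c(g\Delta')\big)M(\chi_g)^*.$$
The right side is the product of a row, a diagonal matrix and the adjoint of the row. By \eqref{bounds} and \eqref{module}, its norm is $\lesssim(1+r)T^Ce^{-T}\|c\|$. Summing over $r\leq2T+C$ and over $\Delta'$ gives $\|\tau\|\lesssim T^{C+2}e^{-T}$, which tends to $0$.
\end{proof}

The next lemma is the defect diminishing argument of \cite{DGLT20}, written for C$^*$-algebras.

\begin{lemma}\label{stability}
Let $\mathcal L$ be a unital C$^*$-algebra with norm ultrapower $D$, and let $\rho:\Gamma\to\cU(D)$ be a homomorphism with $\rH^2(\Gamma,D)=0$. Then $\rho$ is represented by a sequence of homomorphisms $\Gamma\to\cU(\mathcal L)$.
\end{lemma}

\begin{proof}
Take a finite presentation $\Gamma=\langle S\mid R\rangle$ with $S\subset\Gamma$, and let $F$ be the free group on $S$. For a homomorphism $\pi:F\to\cU(\mathcal L)$, put $\operatorname{def}(\pi)=\max_{r\in R}\|\pi(r)-1\|$. If this is positive, call $\pi'$ an {\it improvement} of $\pi$ when
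$$\operatorname{def}(\pi')\leq\operatorname{def}(\pi)/2\quad\text{and}\quad\max_{s\in S}\|\pi'(s)-\pi(s)\|\leq\operatorname{def}(\pi)^{1/2}.$$
Lift $\rho$ to homomorphisms $\rho_k:F\to\cU(\mathcal L)$. Improve each $\rho_k$ for as long as possible, and pass to the limit if the process does not stop. The generators move by at most $4\operatorname{def}(\rho_k)^{1/2}$ in total, so the new sequence still represents $\rho$. We may thus assume that each $\rho_k$ either has defect $0$ or has no improvement.

Suppose that $\delta_k=\operatorname{def}(\rho_k)>0$ for $\omega$-almost all $k$. Choose a section $g\mapsto\bar g$ of $F\to\Gamma$ which fixes $S$, and write
$$\rho_k(\bar g)\rho_k(\bar h)=(1+\delta_kc_k(g,h))\rho_k(\overline{gh}).$$
For fixed $g,h$, the sequence $c_k(g,h)$ is bounded. By unitarity and associativity, it defines a skew-adjoint $2$-cocycle $c$ with values in $D$. So $c(g,h)=\beta(g)+g\cdot\beta(h)-\beta(gh)$ for some $\beta:\Gamma\to D$, and we may take $\beta(g)=(\beta_k(g))_k$ with all $\beta_k(g)$ skew-adjoint. The maps $g\mapsto\exp(-\delta_k\beta_k(g))\rho_k(\bar g)$ are then multiplicative up to $o(\delta_k)$ along $\omega$. On $S$, they differ from $\rho_k$ by $O(\delta_k)$. Their values on $S$ thus define improvements of $\rho_k$ for $\omega$-almost all $k$, a contradiction. Hence $\omega$-almost every $\rho_k$ factors through $\Gamma$, and the others can be replaced by the trivial homomorphism.
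\end{proof}

\subsection{Proof of Theorem \ref{SU}}
Write $\Gamma$ as a quotient of a finitely generated free group $F$. Let $B=C^*(F)$, and let $J$ be the kernel of $q:B\to C^*(\Gamma)$. Fix $t_0\in(0,n)$, and put
$$\mathcal A=\mathbb B(\rL^2(\bS)),\qquad\mathcal B=\mathcal A\otimes_{\max}B,\qquad Q=\mathcal A\otimes_{\max}C^*(\Gamma).$$
We also write $q$ for the quotient map $\mathcal B\to Q$. Its kernel $\mathcal J$ is the closure of $\mathcal A\odot J$.

The action of $\Gamma$ on $\bS$ is topologically amenable, so the full crossed product $\mathcal N=C(\bS)\rtimes\Gamma$ is nuclear \cite[Chapters 4 and 5]{BO08}. Let $\iota:\mathcal N\to Q$ be the $*$-homomorphism with $\iota(f)=M_0(f)\otimes1$ and $\iota(u_g)=\sigma_0(g)\otimes u_g$. By (L2), it has a u.c.p. lift $\theta:\mathcal N\to\mathcal B$. Kasparov's version of Stinespring's theorem \cite{Ka80} gives a unital C$^*$-algebra $\mathcal L$, a projection $p\in\mathcal L$ with $p\mathcal Lp=\mathcal B$, and a unital $*$-homomorphism $\pi:\mathcal N\to\mathcal L$ with $p\pi(x)p=\theta(x)$. Let $D$ be the norm ultrapower of $\mathcal L$.

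We now use the construction of Connes and Higson \cite{CH90}. Let $(e_k)_k$ be an approximate unit of $J$ which is quasicentral in $B$. Let $h\in pDp$ be the class of the sequence $1\otimes t_0(1-e_k)\in\mathcal B$. Then $h$ commutes with $\mathcal B$ and annihilates $\mathcal J$. So there is a $*$-homomorphism
$$\alpha:C_0((0,t_0],Q)\to D,\qquad\alpha(f\otimes q(y))=f(h)y\quad(f\in C_0((0,t_0]),\ y\in\mathcal B).$$
For $x\in\mathcal N$, the element $z=(1-p)\pi(x)p$ satisfies $z^*z=\theta(x^*x)-\theta(x)^*\theta(x)\in\mathcal J$. Thus $zh=0$, and $\pi(x)\alpha(f)=\alpha(\iota(x)f)$ for all $f\in C_0((0,t_0],Q)$. It follows that
$$\Pi(f,x)=\alpha(f-\iota(x))+\pi(x)$$
is a unital $*$-homomorphism into $D$ from the mapping cylinder
$$\mathcal E=\{(f,x)\in C([0,t_0],Q)\oplus\mathcal N\mid f(0)=\iota(x)\}.$$
Let $\Psi$ be the map from $D$ to the ultrapower of $Q$ induced by $y\mapsto q(pyp)$. Since $q(e_k)=0$, we have $\Psi(\alpha(f))=f(t_0)$. Also, $\Psi(\pi(x))=\iota(x)$. Hence
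\begin{equation}\label{endpoint}
\Psi(\Pi(f,x))=f(t_0)\quad\text{for all }(f,x)\in\mathcal E.
\end{equation}

By the continuity in Lemma \ref{series}, we can define
$$\rho(g)=\Pi\big((\sigma_t(g)\otimes u_g)_t,u_g\big),\qquad M(f)=\Pi\big((M_t(f)\otimes1)_t,f\big),$$
for $g\in\Gamma$ and $f\in C^\infty(\bS)$. The covariance relation and the bounds \eqref{bounds} hold already in $\mathcal E$. For the second coordinate, this is the case $t=0$, since $M_0$ is isometric for the supremum norm. By Proposition \ref{vanishing} and Lemma \ref{stability}, $\rho$ is represented by homomorphisms $\rho_k:\Gamma\to\cU(\mathcal L)$.

Let $\phi$ be the vector state of $\mathcal A$ given by the constant function $1$. Define u.c.p. maps $\psi_k:C^*(\Gamma)\to B$ by $\psi_k(u_g)=(\phi\otimes\mathrm{id})(p\rho_k(g)p)$. By \eqref{endpoint},
$$\lim_{k\to\omega}q(\psi_k(u_g))=\phi(\sigma_{t_0}(g))\,u_g=\Big(\int_\bS P(g0,\xi)^{(n-t_0)/2}\,d\xi\Big)u_g$$
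in norm, for every $g\in\Gamma$. The integral tends to $1$ as $t_0\to n$. So the identity map of $C^*(\Gamma)=B/J$ is a point-norm limit of liftable u.c.p. maps. It is liftable by (L2), and $C^*(\Gamma)$ has the LP by (L1). \qed

\subsection{Proof of Theorem \ref{D}}
By Theorem \ref{E}, we may pass freely to finite index subgroups and to quotients by finite normal subgroups. The group $\SU(n,1)$ contains $\SO(n,1)$ as a closed subgroup, and it has a torsion-free cocompact lattice. So the last assertion of Theorem \ref{D} follows from Theorems \ref{E} and \ref{SU}.

Let $\Gamma$ be a lattice in a semisimple group $G$. Suppose first that $G$ has rank at least two. If some factor has rank at least two, then Theorem \ref{C} applies. Otherwise, $G$ has at least two factors, and each contains a discrete copy of $\F_2$. Then $\F_2\times\F_2$ measurably embeds into $\Gamma$. Since $C^*(\F_2\times\F_2)$ fails the LLP \cite{Io26,Ro26}, Theorem \ref{E} shows that $C^*(\Gamma)$ fails the LP.

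Suppose next that $G$ has rank one over a non-archimedean field. Then $G$ acts properly on a locally finite biregular tree, so it does not have property (T). Modulo a finite kernel, $\Gamma$ is a discrete subgroup of the automorphism group of the tree. That group has a lattice which is free. Hence $C^*(\Gamma)$ has the LP, by (L1) and Theorem \ref{E}.

Finally, suppose that $G$ is a real Lie group of rank one. If it is locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$, then it does not have property (T), and the first paragraph gives the LP. Otherwise, $G$ is locally isomorphic to $\Sp(n,1)$, $n\geq2$, or to $\mathrm F_{4(-20)}$. Then it has property (T), and it has a closed subgroup with finite center which is locally isomorphic to $\Sp(2,1)$. By Theorem \ref{E}, it suffices to refute the LP for one torsion-free cocompact lattice $\Lambda<\Sp(2,1)$.

By \cite{VZ84,Vo84}, $\Sp(2,1)$ has an irreducible unitary representation $V$ with $\rH^2(\mathfrak g,K;V)\neq0$. It is the representation $A_{\mathfrak q}$ with Levi subgroup $\mathrm U(1)\times\Sp(1,1)$. By Kuga's lemma \cite[Chapter II]{BW00}, this gives a non-zero equivariant $V$-valued $2$-form on the quaternionic hyperbolic plane which is closed and coclosed. On the compact quotient by $\Lambda$, such a form is orthogonal to all exact forms, so it is not exact. Hence $\rH^2(\Lambda,V)\neq0$. As $\Lambda$ has property (T), Theorem \ref{F} shows that $C^*(\Lambda)$ fails the LP. \qed

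\end{document}
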